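\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\cc}{\mathrm{CC}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
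\newtheorem{no}[equation]{Notation}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title[Characteristic cycles of character sheaves]{Characteristic cycles of character sheaves:\\ symplectic leaves and limits of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the indicator function of a symplectic leaf has an effective characteristic cycle, on any symplectic variety whose singularities are conical. For a nilpotent orbit, this cycle is the limit at $q=1$ of a component of the variety of Langlands parameters. We deduce a formula for the characteristic cycle of every character sheaf on a complex reductive group, in terms of these limits and of Green functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $G$ be a connected complex reductive group, with Lie algebra $\frg$ and nilpotent cone $\cN$. Identify $\frg^*$ with $\frg$ by an invariant form. The category $\Ch_c(G/G)$ of constructible character sheaves is defined by a microlocal condition: the singular support must lie in the Lagrangian
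\[
\Lambda_G=\{(g,\xi)\in G\times\cN:\Ad_g\xi=\xi\}\subset T^*G .
\]
Li \cite{Li} describes this category by modules over explicit algebras. That description does not say which components of $\Lambda_G$ occur for a given sheaf, or with which multiplicities. These are the questions studied here.

Let $\Pi$ be the set of conjugacy classes of pairs $(e,a)$, where $e\in\cN$ and $a$ is a connected component of $Z_G(e)$. It indexes the components $\Lambda_{e,a}$ of $\Lambda_G$. It also indexes the components $\cY_{e,a}$ of
\[
\cY=\{(g,\xi,r)\in G\times\cN\times\CC^\times:\Ad_g\xi=r^2\xi\}.
\]
When $q=r^2$ is a prime power, the fiber of $\cY$ at $r$ is the variety of Weil--Deligne parameters with values in $G$ that are trivial on inertia. Let $Z_{e,a}$ be the cycle of the fiber of $\cY_{e,a}$ at $r=1$. It is effective, and it equals $[\Lambda_{e,a}]$ plus components lying over smaller orbits.

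Let $t\in G$ be semisimple, with centralizer $\frl\subset\frg$. Near $t$, a character sheaf $A$ is the Fourier transform of a complex $F_t(A)$ on the nilpotent cone of $\frl$; see Section~\ref{sec:local}.

\begin{thm}[Theorem~\ref{thm:main}]\label{intro:main}
For every $A\in\Ch_c(G/G)$,
\[
\cc(A)=\sum_{(e,a)\in\Pi}\kappa_{e,a}(A)\,Z_{e,a},\qquad \kappa_{e,a}(A)=\chi\bigl(F_t(A)_e\bigr),
\]
where $t$ is any semisimple element of $a$. If $A$ is perverse, then $\kappa_{e,a}(A)\ge0$, and $\Lambda_{e,a}$ occurs in $\cc(A)$ with multiplicity at least $\kappa_{e,a}(A)$.
\end{thm}

The numbers $\kappa_{e,a}(A)$ are computed from the modules of \cite{Li} and the generalized Green polynomials. The cycles $Z_{e,a}$ do not depend on $A$. For example, the characteristic cycle of the sign summand of the Grothendieck--Springer sheaf is $\sum Z_{e,a}$, the cycle of the whole fiber of $\cY$ at $r=1$.

Theorem~\ref{intro:main} rests on a general property of symplectic singularities. We say that a symplectic variety has \emph{conical singularities} if it is locally the product of a symplectic vector space and a symplectic cone (Definition~\ref{def:chart}). Nilpotent cones and finite symplectic quotients are examples.

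\begin{thm}[Theorem~\ref{thm:leaf}, Corollary~\ref{cor:effective}]\label{intro:leaf}
Let $S$ be a symplectic leaf of a symplectic variety with conical singularities. Then the characteristic cycle of the indicator function $\one_S$ is effective.
\end{thm}

The extension by zero of the constant sheaf on $S$ is usually not perverse up to shift, so the positivity for perverse sheaves does not apply. For nilpotent orbits the cycle has a direct description.

\begin{thm}[Theorem~\ref{thm:orbit}]\label{intro:orbit}
Let $O\subset\frg$ be a nilpotent orbit. Then
\[
\cc(\one_O)=\lim_{c\to0}\ \Bigl[\,\overline{\{(\xi,x)\in O\times\frg:[x,\xi]=c\,\xi\}}\,\Bigr].
\]
\end{thm}

\begin{cor}[Corollaries~\ref{cor:full} and~\ref{cor:types}]
\leavevmode
\begin{enumerate}
\item In every type, the singular support of $\IC(\overline{O})$ contains the conormal variety of every orbit $O'\subset\overline O$. Its multiplicity is at least the total dimension of the stalk along $O'$.
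\item We have $Z_{e,a}=[\Lambda_{e,a}]$ for all $(e,a)$ if and only if every simple factor of $G$ has type $A_n$, $B_2$ or $B_3$.
\end{enumerate}
\end{cor}

\begin{rmk}
Two things are not achieved here. First, we give no closed formula for the coefficients of $Z_{e,a}$. They reduce to one non-negative integer for each pair of orbits $O'<O$ in a centralizer $\frl$ with $O'$ distinguished, and we evaluate these only in the simplest case. Second, Theorem~\ref{intro:leaf} assumes conical singularities. Kaledin has conjectured that this always holds at the level of formal completions \cite{Ka09}; see \cite{NO} for progress.
\end{rmk}

\subsection{Ideas and strategies}
Let $\omega$ be the symplectic form on a leaf $S$, and let $v$ be a vector field that rescales the Poisson bracket. Then $\alpha=\iota_v\omega$ is a primitive of $\omega$. We translate the conormal bundle of $S$ by $c\alpha$, take the closure, and let $c$ tend to $0$. The limit is an effective conic Lagrangian cycle, so it corresponds to some constructible function.

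The cycles for $c\neq0$ are not Lagrangian, because $\alpha$ is not closed. However, $\alpha(v)=0$. Near a given point we can change $v$ by a Hamiltonian vector field and make it radial. The whole family then avoids the graph of the radial covector field away from that point, so the local index is independent of $c$. For $c\ne0$ the index at a boundary point is visibly zero. Hence the function is $\one_S$.

On the nilpotent cone, $v$ is the Euler field and the translated conormal bundle is given by $[x,\xi]=c\xi$. Exponentiating gives the equation of $\cY$. As in \cite{Li,LN}, we pass from Lie algebras to the group by working near each semisimple element.

\subsection{Earlier work}
The description of character sheaves by nilpotent singular support is due to Mirkovi\'c--Vilonen \cite{MV} and Ginzburg. Evens and Mirkovi\'c \cite{EM} showed that microlocal multiplicities equal stalk dimensions on the affine Grassmannian and on nilpotent cones of type $A$. Their argument uses torus actions, and it was extended by Finkelberg and Kubrak \cite{FK}. No such torus exists at a distinguished orbit. Theorem~\ref{intro:leaf} shows that the equality then persists as an inequality.

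Characteristic cycles are known to arise as limits of \emph{Lagrangian} families, in the work of Ginzburg \cite{Gi}, Schmid--Vilonen \cite{SV} and Rossmann \cite{Ro}. Our family is of a different kind. The index of Section~\ref{sec:index} is a topological form of the cosection localization of Kiem and Li \cite{KL}.

The degeneration of Langlands parameters at $q\equiv1$ is central to Taylor's Ihara avoidance \cite{Ta} and to Shotton's Breuil--M\'ezard theorem \cite{Sh}, both for $GL_n$. The moduli spaces for general $G$ are studied in \cite{DHKM}. Sempliner and Yang \cite{SY} recently used $q$-commuting schemes to prove that the commuting scheme is normal and Cohen--Macaulay.

\section{Preliminaries on characteristic cycles}

\subsection{Constructible functions}
We recall standard facts from \cite{Mac} and \cite[Chapter IX]{KS}. Let $M$ be a complex manifold of dimension $n$. For an irreducible locally closed analytic subset $Y$ with analytic closure, let $\Lambda_Y\subset T^*M$ be the closure of the conormal bundle of $Y_\reg$. The characteristic cycle is an isomorphism $\cc$ from constructible functions to conic Lagrangian cycles. It is determined by
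\[
\cc(\Eu_{\overline Y})=(-1)^{\dim Y}[\Lambda_Y],
\]
where $\Eu$ is the local Euler obstruction. For a constructible complex $A$, we write $\cc(A)$ for the cycle of the function $z\mapsto\chi(A_z)$. If $A$ is perverse, then $\cc(A)$ is effective and its support is the singular support of $A$.

Choose coordinates $z_1,\dots,z_n$ centered at $p\in M$. Let $\Gamma\subset T^*M$ be the graph of the smooth section $\sum\bar z_i\,dz_i$, oriented by its projection to $M$. The \emph{local index formula} says that $(p,0)$ is isolated in the intersection of $\Gamma$ with any conic Lagrangian, and that
\begin{equation}\label{eq:index}
\varphi(p)=\bigl(\cc(\varphi)\cdot\Gamma\bigr)_{(p,0)} .
\end{equation}
For $\varphi=\Eu_Y$ this is MacPherson's definition of the Euler obstruction.

\subsection{An index for non-Lagrangian cycles}\label{sec:index}
Let $M$ be a neighborhood of $p=0$ in $\CC^n$. Let $u=\sum w_iz_i\partial_i$ with all $w_i>0$, and put
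\[
K=\{(z,\eta)\in T^*M:\eta(u(z))=0\}.
\]

\begin{lem}\label{lem:index}
Let $\cX\subset K\times\CC$ be a closed analytic subset of pure dimension $n+1$, with no component contained in a fiber over $\CC$. Let $X^c$ be the cycle of its fiber at $c\in\CC$. Then $X^c$ meets $\Gamma$ at most in $(p,0)$, and the intersection number $(X^c\cdot\Gamma)_{(p,0)}$ is independent of $c$.
\end{lem}

\begin{proof}
On $\Gamma$ we have $\eta(u)=\sum w_i|z_i|^2$, so $K\cap\Gamma=\{(p,0)\}$. The Thom class of $\Gamma$ therefore restricts to a class in $H^{2n}(K,K\smallsetminus\{(p,0)\})$. Cap product with it is a homomorphism $H^{BM}_{2n}(K)\to\ZZ$, which sends the class of a cycle to its intersection number with $\Gamma$.

The class of $X^c$ is the Gysin restriction of $[\cX]\in H^{BM}_{2n+2}(K\times\CC)$ to $K\times\{c\}$. For every $c$, this restriction is the inverse of the pullback isomorphism $H^{BM}_{2n}(K)\simeq H^{BM}_{2n+2}(K\times\CC)$. So the class of $X^c$ does not depend on $c$.
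\end{proof}

\section{Symplectic leaves}\label{sec:leaves}

In this section we compute $\cc(\one_S)$ for a symplectic leaf $S$. The plan is as follows:
\begin{itemize}
\item Section~\ref{sec:charts}: set up conical charts and compare Liouville fields.
\item Section~\ref{sec:degeneration}: construct the degeneration and identify its limit.
\item Section~\ref{sec:nilpotent}: specialize to the nilpotent cone.
\end{itemize}

\subsection{Conical charts}\label{sec:charts}
Let $Z$ be a symplectic variety in the sense of Beauville. Thus $Z$ is normal, and $Z_\reg$ carries a symplectic form which extends holomorphically to a resolution. By Kaledin \cite{Ka06}, $Z$ has finitely many symplectic leaves. They are smooth locally closed subvarieties, namely the connected components of the loci where the Poisson bracket has a given rank.

\begin{defn}\label{def:chart}
A \emph{symplectic cone} is an affine symplectic variety $Z'$ whose coordinate ring is positively graded, such that the bracket is homogeneous of some degree $-d<0$ and the vertex $o$ is a leaf.

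A \emph{conical chart} at $p\in Z$ is an analytic Poisson isomorphism from a neighborhood of $p$ to a neighborhood of $(0,o)$ in $\CC^{2k}\times Z'$, where $Z'$ is a symplectic cone. We say that $Z$ has \emph{conical singularities} if every point has a conical chart.
\end{defn}

The vertex is the only zero-dimensional leaf of $Z'$, since such leaves are finite in number and hence fixed by $\CC^\times$.

\begin{eg}\label{eg:charts}
\leavevmode
\begin{enumerate}
\item The nilpotent cone $\cN$ has conical singularities. By the Weinstein splitting theorem, near $e\in\cN$ it is the product of the orbit of $e$ and the intersection of $\cN$ with a Slodowy slice. This intersection is a symplectic cone for the Kazhdan grading \cite{GG}.
\item The quotient of a symplectic vector space $V$ by a finite group of symplectic automorphisms has conical singularities. Near a vector with stabilizer $H$, it is the product of $V^H$ and $(V^H)^\perp/H$.
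\end{enumerate}
\end{eg}

\begin{defn}
A \emph{Liouville field} on an open subset of $Z$ is a holomorphic vector field $v$ such that
\[
v\{f,g\}=\{vf,g\}+\{f,vg\}-\{f,g\}.
\]
\end{defn}

The flow of a Liouville field rescales the bracket, so $v$ is tangent to every leaf. A conical chart has a preferred Liouville field $u$. It acts with weight $\frac12$ on the linear functions of $\CC^{2k}$, and with weight $j/d$ on the functions of degree $j$ on $Z'$.

\begin{lem}\label{lem:hamiltonian}
Let $u$ be the Liouville field of a conical chart at $p$, and let $v$ be any Liouville field near $p$. Then $v-u=\{g,-\}$ for some holomorphic function $g$ near $p$.
\end{lem}

\begin{proof}
Let $U$ be the product of a small ball in $\CC^{2k}$ with the intersection of $Z'$ and a small ball, in an embedding by homogeneous functions. The difference $v-u$ preserves the bracket, so it corresponds to a closed holomorphic $1$-form on $U_\reg$.

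The action of $\mathbb{R}_{>0}$ shows that $U_\reg$ is homotopy equivalent to $Z'_\reg$. By Namikawa \cite{Na}, the algebraic fundamental group of $Z'_\reg$ is finite. Since $\pi_1(Z'_\reg)$ is finitely generated, we get $H^1(U_\reg,\CC)=0$. So the $1$-form has a primitive, which extends to $U$ by normality. Up to sign, this primitive is $g$.
\end{proof}

\subsection{The Liouville degeneration}\label{sec:degeneration}
Replace $Z$ by an open subset if necessary. Embed it as a closed subset of a manifold $M$ of dimension $n$, and let $v$ be a Liouville field on $Z$. For $z\in Z$ the bracket defines a skew map
\[
\pi_z:T^*_zM\to T_zM,\qquad \pi_z(dg)=\{g,-\}(z).
\]
Its image is the tangent space to the leaf through $z$, and its kernel is the conormal space to that leaf.

\begin{defn}
For a leaf $S$, put
\[
\cX_S^\circ=\{(z,\eta,c)\in T^*M\times\CC:\ z\in S,\ \pi_z(\eta)=c\,v(z)\}.
\]
Let $\cX_S$ be its closure, and let $Z_S$ be the cycle of the fiber of $\cX_S$ at $c=0$.
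\end{defn}

Since $v$ is tangent to $S$, the set $\cX_S^\circ$ is an affine bundle of rank $n-\dim S$ over $S\times\CC$. It is the part over $S$ of the analytic set $\{z\in\overline S,\ \pi_z(\eta)=c\,v(z)\}$. Hence $\cX_S$ is analytic of pure dimension $n+1$, and none of its components lies in a fiber.

The fiber at $c=0$ lies in $\{\pi_z(\eta)=0\}$, which is the union of the conormal bundles of the leaves. These have dimension $n$. So $Z_S$ is an effective conic Lagrangian cycle.

\begin{thm}\label{thm:leaf}
If $Z$ has conical singularities, then $Z_S=\cc(\one_S)$.
\end{thm}

\begin{proof}
Let $\varphi$ be the constructible function with $\cc(\varphi)=Z_S$. It vanishes outside $\overline S$. Near a point of $S$ we have $\cX_S=\cX_S^\circ$, so $Z_S$ is the conormal bundle of $S$ with multiplicity one. Since $\dim S$ is even, $\varphi=1$ on $S$. It remains to prove that $\varphi(p)=0$ for $p\in\overline S\smallsetminus S$. Choose a conical chart at $p$, with Liouville field $u$.

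\emph{Step 1: we may assume $v=u$.} Let $g$ be given by Lemma~\ref{lem:hamiltonian}, and extend it to $M$ near $p$. The map
\[
(z,\eta,c)\longmapsto(z,\eta-c\,dg,c)
\]
is an automorphism of $T^*M\times\CC$ near $p$, and it is the identity on the fiber $c=0$. It carries the family defined by $v$ to the family defined by $u$.

\emph{Step 2: we may choose the embedding.} Suppose that $M$ is a closed submanifold of $M'$. Then the family for $M'$ is the preimage of the family for $M$ under $T^*M'|_M\to T^*M$. The same holds for characteristic cycles, so $\varphi$ is unchanged. Any two embeddings of the germ $(Z,p)$ become isomorphic after such enlargements.

We may therefore take $M$ open in $\CC^{2k}\times\CC^m$, where the coordinates $y_1,\dots,y_m$ of $\CC^m$ are homogeneous generators of $\CC[Z']$. Then $u$ is the restriction of a diagonal linear vector field with positive weights, as in Section~\ref{sec:index}.

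\emph{Step 3: the index is constant.} On $\cX_S$ we have
\[
c\cdot\eta(u)=\eta(\pi_z(\eta))=0,
\]
because $\pi_z$ is skew. The locus $c\ne0$ is dense, so $\cX_S\subset K\times\CC$. By \eqref{eq:index} and Lemma~\ref{lem:index},
\[
\varphi(p)=(Z_S\cdot\Gamma)_{(p,0)}=(X_S^1\cdot\Gamma)_{(p,0)},
\]
where $X_S^1$ is the fiber at $c=1$.

\emph{Step 4: the index vanishes.} We claim that $(p,0,1)\notin\cX_S$. Let $w_i>0$ be the weight of $y_i$, and let $\eta_j$ be the coefficient of $dy_j$ in $\eta$. The $y_i$ Poisson commute with the coordinates of $\CC^{2k}$. So the equation $\pi_z(\eta)=c\,u(z)$ implies
\[
c\,w_i\,y_i=\sum_j\eta_j\,\{y_j,y_i\}(y)\qquad(1\le i\le m).
\]
The brackets $\{y_j,y_i\}$ vanish at $o$, because $o$ is a leaf. The right side is therefore bounded by a constant times $|\eta|\,|y|$. For $(z,\eta,c)$ close to $(p,0,1)$, this forces $y=0$.

Points with $y=0$ lie on the leaf through $p$, so they are not in $S$. Thus a neighborhood of $(p,0,1)$ misses $\cX_S^\circ$, which proves the claim. Hence $\varphi(p)=0$.
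\end{proof}

\begin{cor}\label{cor:effective}
Let $Z$ be a symplectic variety with conical singularities, closed in a smooth variety. Then
\[
\cc(\one_S)=\sum_{S'\subset\overline S}z_{S',S}\,[\Lambda_{S'}],\qquad z_{S',S}\in\ZZ_{\ge0},\quad z_{S,S}=1 .
\]
If $\varphi$ is constant on leaves, the multiplicity of $\Lambda_{S'}$ in $\cc(\varphi)$ is $\sum_S z_{S',S}\,\varphi(S)$. In particular it is at least $\varphi(S')$ when $\varphi\ge0$.
\end{cor}

\begin{proof}
The first statement is local. Near any point, a conical chart supplies a Liouville field, so Theorem~\ref{thm:leaf} applies. The other statements follow by linearity.
\end{proof}

\begin{eg}\label{eg:kleinian}
Let $Z$ be a Kleinian singularity, with open leaf $S$ and vertex $o$. Let $\mu$ be the Milnor number of a generic hyperplane section through $o$. A nearby parallel section has Euler characteristic $1-\mu$, so $\Eu_Z(o)=1-\mu$. Thus $z_{o,S}=\mu-1$.

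In type $A$ the section is a node, and $z_{o,S}=0$. In type $D_4$, with equation $x^3+y^3+z^2=0$, the section is a cusp, and $z_{o,S}=1$.
\end{eg}

\subsection{Nilpotent orbits}\label{sec:nilpotent}
Take $Z=\cN$ and $M=\frg$. Write points of $T^*\frg$ as $(\xi,x)$, where $\xi$ is the base point. With a suitable choice of sign for the bracket, $\pi_\xi(x)=[x,\xi]$. The bracket is linear, so the Euler field $v(\xi)=\xi$ is a Liouville field. For a nilpotent orbit $O$ we get
\[
\cX_O^\circ=\{(\xi,x,c):\xi\in O,\ [x,\xi]=c\,\xi\}.
\]
Theorem~\ref{thm:leaf} and Example~\ref{eg:charts} now give the following.

\begin{thm}\label{thm:orbit}
The cycle $Z_O$ of the fiber of $\cX_O$ at $c=0$ equals $\cc(\one_O)$. Consequently, for any $G$-equivariant constructible complex $F$ on $\cN$,
\[
\cc(F)=\sum_O\chi(F_e)\,Z_O,
\]
where $e$ denotes a point of $O$.
\end{thm}

We use Lusztig's parity theorem \cite[Theorem 24.8]{Lu}: the simple $G$-equivariant perverse sheaves on $\cN$ have no cohomology sheaves in odd degrees. It follows that $\chi(F_e)\ge0$ for every equivariant perverse sheaf $F$, and that $\chi(F_e)$ is the total dimension of $F_e$ when $F$ is simple.

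\begin{cor}\label{cor:full}
Let $F$ be a simple equivariant perverse sheaf on $\cN$, and let $e\in O'$. Then $\Lambda_{O'}$ occurs in $\cc(F)$ with multiplicity at least $\dim H^*(F_e)$. In particular, the singular support of $\IC(\overline O)$ is $\bigcup_{O'\subset\overline O}\Lambda_{O'}$.
\end{cor}

\begin{proof}
The inequality follows from Corollary~\ref{cor:effective} and parity. The stalks of $\IC(\overline O)$ are nonzero in degree $-\dim O$ at every point of $\overline O$, which gives the last statement.
\end{proof}

\section{Character sheaves on reductive groups}\label{sec:groups}

We now pass from Lie algebras to $G$. The plan is as follows:
\begin{itemize}
\item Section~\ref{sec:components}: define the cycles $Z_{e,a}$.
\item Section~\ref{sec:local}: describe both sheaves and parameters near a semisimple element.
\item Section~\ref{sec:matching}: compare the two descriptions and prove the main theorem.
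\item Section~\ref{sec:mult}: study the coefficients of $Z_{e,a}$.
\end{itemize}
Throughout, an object of $\Ch_c(G/G)$ is regarded as an equivariant complex on $G$, and $T^*G=G\times\frg$ by left translation.

\subsection{Components of the space of parameters}\label{sec:components}
For $e\in\cN$, choose an $\mathfrak{sl}_2$-triple $(e,h,f)$. Let $\lambda_e:\CC^\times\to G$ be the cocharacter with derivative $h$, so that $\Ad_{\lambda_e(r)}e=r^2e$.

\begin{no}
For $(e,a)\in\Pi$, we put:
\begin{enumerate}
\item $\cY^\circ_{e,a}=G\cdot\{(z\,\lambda_e(r),e,r):z\in a,\ r\in\CC^\times\}$;
\item $\cY_{e,a}$, the closure of $\cY^\circ_{e,a}$ in $\cY$;
\item $\Lambda_{e,a}$, the closure of the fiber of $\cY_{e,a}^\circ$ at $r=1$;
\item $Z_{e,a}$, the cycle of the fiber of $\cY_{e,a}$ at $r=1$;
\item $m_{e,a}(A)$, the multiplicity of $\Lambda_{e,a}$ in $\cc(A)$, for $A\in\Ch_c(G/G)$.
\end{enumerate}
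\end{no}

The set $\cY^\circ_{e,a}$ does not depend on the triple, since two choices of $h$ are conjugate under the unipotent radical of $Z_G(e)$, which is connected.

The part of $\cY$ with $\xi\in G\cdot e$ is a torsor under the centralizers over $(G\cdot e)\times\CC^\times$. It is therefore smooth over $\CC^\times$, and the sets $\cY^\circ_{e,a}$ are its connected components. Each has dimension $\dim G+1$. It follows that the $\Lambda_{e,a}$ are the irreducible components of $\Lambda_G$, and that
\begin{equation}\label{eq:triangular}
Z_{e,a}\in[\Lambda_{e,a}]+\sum_{G\cdot e'\,\subset\,\overline{G\cdot e}\,\smallsetminus\, G\cdot e}\ZZ_{\ge0}\,[\Lambda_{e',a'}].
\end{equation}
So the $Z_{e,a}$ form a basis of the group of Lagrangian cycles supported on $\Lambda_G$.

\subsection{Local models}\label{sec:local}
Fix a semisimple $t\in G$. Put $L=Z_G(t)^\circ$, with Lie algebra $\frl$ and nilpotent cone $\cN_L$. Define $j(x)=t\exp(x)$ for $x\in\frl$.

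Let $U\subset\frl$ be the set of elements whose eigenvalues in a fixed faithful representation of $G$ have absolute value less than $\epsilon$. It is open, invariant and star-shaped. Let $D=\{|c|<\epsilon\}$. For small $\epsilon$, the following hold for all $x\in U$ and $c\in D$:
\begin{enumerate}
\item the map $G\times U\to G$, $(k,x)\mapsto k\,j(x)\,k^{-1}$, is a submersion;
\item $\Ad_{j(x)}-e^c$ is invertible on the $\Ad_t$-stable complement of $\frl$ in $\frg$;
\item the eigenvalues of $\ad\,x-c$ have absolute value less than $2\pi$.
\end{enumerate}
Here $e^c$ is the exponential of $c$.

Let $O\subset\cN_L$ be an $L$-orbit and $e\in O$. Then $t\in Z_G(e)$. We write $[O,t]\in\Pi$ for the class of $e$ together with the component containing $t$. Every element of $\Pi$ arises this way for some $t$, because every component of $Z_G(e)$ contains a semisimple element.

For a cycle on $G\times\frg$ that is invariant under $G$, its \emph{restriction at $t$} is the cycle on $U\times\frg$ defined as follows. Pull it back along the submersion
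\[
G\times U\times\frg\to G\times\frg,\qquad(k,x,\xi)\mapsto(k\,j(x)\,k^{-1},\Ad_k\xi),
\]
and remove the factor $G$. We view the cycles $\Lambda_O$ and $Z_O$ of Section~\ref{sec:nilpotent}, formed for $\frl$, as cycles in the variables $(x,\xi)\in U\times\frl$.

\begin{lem}\label{lem:parameters}
The restrictions at $t$ of $[\Lambda_{e,a}]$ and of $Z_{e,a}$ are
\[
\sum_{[O,t]=(e,a)}[\Lambda_O]\qquad\text{and}\qquad\sum_{[O,t]=(e,a)}Z_O .
\]
\end{lem}

\begin{proof}
Put $r=\exp(c/2)$. By (2), the equation $\Ad_{j(x)}\xi=r^2\xi$ forces $\xi\in\frl$. On $\frl$ it reads $(\exp(\ad\,x-c)-1)\xi=0$. By (3), this is equivalent to $[x,\xi]=c\xi$. So the preimage of $\cY$ in $U\times\frg\times D$ is the union of the sets $\cX_O^\circ$, restricted to $U\times D$.

Next we identify the components. Let $(\xi,x,c)\in\cX^\circ_O$, and choose the triple through $\xi$ inside $\frl$. For $0\le s\le1$ we have $[sx,\xi]=sc\,\xi$. Hence $t\exp(sx)\exp(-sch/2)$ is a path in $Z_G(\xi)$ starting at $t$. This shows that $(j(x),\xi,r)\in\cY^\circ_{[O,t]}$.

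Thus the preimage of $\cY^\circ_{e,a}$ is the union of the $\cX^\circ_O$ with $[O,t]=(e,a)$. Pullback along a submersion commutes with taking closures and with taking the divisor $c=0$. Both formulas follow.
\end{proof}

We turn to sheaves. For $A\in\Ch_c(G/G)$, the complex $j^*A[\dim L-\dim G]$ on $U$ is $L$-equivariant with nilpotent singular support. It is perverse if $A$ is, by (1). Since $U$ is star-shaped, it extends uniquely to a character sheaf $A_t$ on $\frl$ \cite[Proposition 4.8]{LN}. The Fourier transform of a character sheaf on $\frl$ is an equivariant complex supported on $\cN_L$ \cite{Mi}. We normalize the transform to be $t$-exact, and define
\[
F_t(A)=\text{the Fourier transform of }A_t .
\]

\begin{lem}\label{lem:sheaves}
We have $\cc(F_t(A))=\sum_O m_{[O,t]}(A)\,[\Lambda_O]$.
\end{lem}

\begin{proof}
Pull $A$ back along the submersion (1). By equivariance, the result is the external product of the constant sheaf on $G$ and $j^*A$. Suppose that $[x,\xi]=0$. The adjoint of the derivative of $\exp$ at $x$ is a power series in $\ad\,x$ with constant term $1$, so it fixes $\xi$. Hence the covector $\xi$ at $j(x)$ pulls back to the covector $\xi$ at $x$.

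Since $\dim G-\dim L$ is even, $\cc(A_t)|_U$ is the restriction of $\cc(A)$ at $t$. By Lemma~\ref{lem:parameters} it equals $\sum_O m_{[O,t]}(A)[\Lambda_O]$. Every $\Lambda_O$ meets $x=0$, so this determines $\cc(A_t)$.

The Fourier transform acts on characteristic cycles by exchanging base and fiber, up to a sign in one variable \cite{Br}. Each $\Lambda_O$ is stable under that sign change, and the lemma follows.
\end{proof}

\subsection{Matching the cycles}\label{sec:matching}

\begin{thm}\label{thm:main}
Let $A\in\Ch_c(G/G)$ and $(e,a)\in\Pi$. The integer $\kappa_{e,a}(A)=\chi(F_t(A)_e)$ is the same for all semisimple $t\in a$, and
\[
\cc(A)=\sum_{(e,a)\in\Pi}\kappa_{e,a}(A)\,Z_{e,a}.
\]
If $A$ is perverse, then $m_{e,a}(A)\ge\kappa_{e,a}(A)\ge0$.
\end{thm}

\begin{proof}
By \eqref{eq:triangular}, there are unique integers $k_{e,a}$ such that $\cc(A)=\sum k_{e,a}Z_{e,a}$. Restrict this identity at a semisimple element $t$. By Lemmas~\ref{lem:parameters} and~\ref{lem:sheaves},
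\[
\cc(F_t(A))=\sum_O k_{[O,t]}\,Z_O .
\]
On the other hand, Theorem~\ref{thm:orbit} for $\frl$ gives
\[
\cc(F_t(A))=\sum_O\chi(F_t(A)_e)\,Z_O,\qquad e\in O .
\]
The cycles $Z_O$ are linearly independent. So $k_{[O,t]}=\chi(F_t(A)_e)$, which proves the first two statements.

If $A$ is perverse, so is $F_t(A)$, and parity gives $\kappa_{e,a}(A)\ge0$. The remaining inequality follows from \eqref{eq:triangular}.
\end{proof}

\begin{rmk}
The class of $A_t$ in the Grothendieck group is a combination of simple character sheaves on $\frl$. These are indexed by a cuspidal datum and an irreducible representation of its relative Weyl group. Under the equivalence of \cite{Li}, the coefficients are found by restricting the modules attached to $A$ to these relative Weyl groups.

The Fourier transforms of the simple objects are the sheaves of the generalized Springer correspondence. Their stalks are given by Lusztig's algorithm \cite[Section 24]{Lu}. So $\kappa_{e,a}(A)$ is computable from the combinatorial data of $A$.
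\end{rmk}

\begin{eg}\label{eg:springer}
Let $A_E$ be the summand of the Grothendieck--Springer sheaf attached to an irreducible representation $E$ of the Weyl group $W$. We normalize so that $A_{\mathrm{triv}}$ is the shifted constant sheaf.

Near $t$, the Grothendieck--Springer sheaf is induced from $W_L$ to $W$ from the corresponding sheaf on $\frl$. The Fourier transform of the latter is the Springer sheaf on $\cN_L$, with the action twisted by the sign character \cite{HK}. Let $\cB^L_e$ be the Springer fiber of $e$ in $L$, with $W_L$ acting trivially on $H^0(\cB_e^L)$. Then
\[
\kappa_{e,a}(A_E)=\dim\Hom_{W_L}\bigl(E\otimes\sgn,\ H^*(\cB_e^L)\bigr).
\]
For $E=\sgn$, all these numbers are $1$. Hence $\cc(A_{\sgn})=\sum_{(e,a)}Z_{e,a}$.
\end{eg}

\subsection{Multiplicities in the special fiber}\label{sec:mult}
For a reductive Lie algebra $\frl$, write $z^{\frl}_{O',O}$ for the integers of Corollary~\ref{cor:effective} on its nilpotent cone.

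\begin{prop}\label{prop:distinguished}
Let $(e',a')\in\Pi$. There is a semisimple $t\in a'$ such that the orbit $O'$ of $e'$ is distinguished in the centralizer $\frl$ of $t$. For any semisimple $t\in a'$, the multiplicity of $\Lambda_{e',a'}$ in $Z_{e,a}$ is
\[
\sum_{[O,t]=(e,a)}z^{\frl}_{O',O}.
\]
\end{prop}

\begin{proof}
The formula follows from Lemma~\ref{lem:parameters}.

For the first statement we follow \cite{So}. Choose a semisimple $t_0\in a'$, and a maximal torus $T_0$ of the centralizer of $t_0$ in $Z_G(e')$. Let $t$ be a general element of $t_0T_0$. Then $\frl$ is the common centralizer of $t_0$ and $T_0$, and $T_0$ is central in $L$. A torus of $L$ that centralizes $e'$ commutes with $t_0$ and $T_0$, so it lies in $T_0$ by maximality. Thus $e'$ is distinguished in $\frl$.
\end{proof}

\begin{cor}\label{cor:types}
The following are equivalent:
\begin{enumerate}
\item $Z_{e,a}=[\Lambda_{e,a}]$ for all $(e,a)\in\Pi$;
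\item every simple factor of $G$ has type $A_n$, $B_2$ or $B_3$.
\end{enumerate}
In this case $m_{e,a}(A)=\kappa_{e,a}(A)$ for every character sheaf $A$.
\end{cor}

\begin{proof}
Assume (2). Then the simple factors of every centralizer $\frl$ again have type $A_n$, $B_2$ or $B_3$. In these types the only distinguished orbit is the regular one. Indeed, distinguished orbits of $\mathfrak{so}_N$ correspond to partitions of $N$ into distinct odd parts, and $5$ and $7$ have only one such partition. If $O'$ is regular, then $z^\frl_{O',O}=0$ for $O\ne O'$. So Proposition~\ref{prop:distinguished} gives (1).

If (2) fails, some centralizer $\frl$ has a simple factor of type $D_4$, $C_3$ or $G_2$. For $B_n$, $D_n$ with $n\ge4$ and for $E_n$ we can take $D_4$. For $C_n$ with $n\ge3$ and for $F_4$ we can take $C_3$.

Let $O$ be the regular orbit of $\frl$. Let $O'$ be subregular in the chosen factor and regular in the others. The transversal singularity of $\cN_L$ along $O'$ is Kleinian of type $D_4$ \cite{Sl}. By Example~\ref{eg:kleinian}, $z^\frl_{O',O}=1$. So $Z_{[O,t]}$ contains $\Lambda_{[O',t]}$, and (1) fails.

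The last statement follows from Theorem~\ref{thm:main}.
\end{proof}

For $GL_n$, condition (1) says that each component of the fiber at $q=1$ lies on exactly one component of the family. This is the geometric fact behind Ihara avoidance in \cite{Ta}. Corollary~\ref{cor:types} lists the groups for which it remains true in our family.

\begin{eg}
Let $G$ have type $G_2$. The simple factors of the proper centralizers $\frl$ have type $A$. The only distinguished non-regular orbit of $\frg$ is the subregular one. Write $1$ for the identity component of a centralizer. By Proposition~\ref{prop:distinguished} and Example~\ref{eg:kleinian},
\[
Z_{\reg,1}=[\Lambda_{\reg,1}]+[\Lambda_{\mathrm{sub},1}],
\]
and $Z_{e,a}=[\Lambda_{e,a}]$ in all other cases. So for every character sheaf $A$ on $G_2$,
\[
m_{\mathrm{sub},1}(A)=\kappa_{\mathrm{sub},1}(A)+\kappa_{\reg,1}(A),
\]
and $m_{e,a}(A)=\kappa_{e,a}(A)$ for every other pair $(e,a)$.
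\end{eg}

\end{document}
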